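\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=30mm]{geometry}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\AK}{\mathrm{AK}}
\newcommand{\KL}{\mathsf D}
\DeclareMathOperator{\cl}{cl}

\begin{document}
\title[Forbidding one intersection below half the uniformity]
{Forbidding one intersection\\ below half the uniformity}
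\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A family of sets is $\ell$-avoiding if no two of its members meet in exactly
$\ell$ elements. Erd\H{o}s and S\'os asked for the largest $(t-1)$-avoiding
families of $k$-subsets of $[n]$. We answer this question whenever
$k\ge(2+\eps)t$ and $n\ge C_\eps k$: the extremal families are exactly the
largest $t$-intersecting families. The constant $2$ is best possible, and
$C_\eps$ must tend to infinity as $\eps\to0$. It follows that, for large
$k\ge(2+\eps)t$, the Frankl--F\"uredi bound $\binom{n-t}{k-t}$ holds from the
optimal threshold $n=(t+1)(k-t+1)$ on. We also show that every
$(t-1)$-avoiding family in our range, with $k$ large, can be made
$t$-intersecting by deleting $e^{-\Omega_\eps(k)}\binom{n-t}{k-t}$ members.
The proofs use the decay of star sizes at every depth, random restrictions,
and a submodular function that records the degrees of the subsets of one
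typical member.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $\F\subseteq\binom{[n]}k$. We call $\F$ \emph{$t$-intersecting} if
$|A\cap B|\ge t$ for all $A,B\in\F$. Erd\H{o}s, Ko and Rado~\cite{EKR} proved
that such a family has at most $\binom{n-t}{k-t}$ members when $n$ is large.
Frankl~\cite{Frankl78} and Wilson~\cite{Wilson} found the exact threshold
$n\ge(t+1)(k-t+1)$. For smaller $n$ the best constructions are the
\emph{Frankl families}
\begin{equation}\label{eq:frankl}
 \K=\Bigl\{A\in\tbinom{[n]}k:|A\cap Z|\ge t+r\Bigr\},\qquad |Z|=t+2r,
\end{equation}
by the complete intersection theorem of Ahlswede and Khachatrian~\cite{AK}.
We write $\AK(n,k,t)$ for the largest size of a Frankl family, and call the
Frankl families of this size \emph{optimal}.

We call $\F$ \emph{$\ell$-avoiding} if $|A\cap B|\ne\ell$ for all $A,B\in\F$.
In 1971 Erd\H{o}s and S\'os (see~\cite{Erdos}) asked how large a
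$(t-1)$-avoiding family can be. Every $t$-intersecting family is an example,
and the main question is when no other family is larger.
Frankl~\cite{Frankl77} treated $t=2$ for large $n$. Frankl and
F\"uredi~\cite{FF} proved that, for $k\ge2t$ and $n\ge n_0(k)$, the maximum is
$\binom{n-t}{k-t}$, attained only by the sets containing a fixed $t$-set.
They also observed that this fails for $k<2t$. Their delta-system argument
needs $n_0(k)$ to be doubly exponential in $k$. A single-exponential variant
of the underlying lemma is due to Janzer, Jin, Sudakov and Wu~\cite{JJSW}.

For smaller $n$, exact results have required $t$ to be small. Keller and
Lifshitz~\cite{KL} and Ellis, Keller and Lifshitz~\cite{EKL} showed that the
maximum is $\AK(n,k,t)$ for $2t\le k\le(1/2-\zeta)n$ and $n\ge n_0(t,\zeta)$.
Kupavskii and Zakharov~\cite{KZ} allowed $t$ to grow polynomially: they
obtained the bound $\binom{n-t}{k-t}$ for large $k$, $t=\lceil k^\beta\rceil$
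and $n=\lceil k^\alpha\rceil$, where $\beta<1/2$ and $\alpha>1+2\beta$.
For $t$ proportional to $k$ there are upper bounds of Frankl and
Wilson~\cite{FW}, when $k-t+1$ is a prime power, and of Frankl and
R\"odl~\cite{FR}. In general these do not determine the maximum. More
background can be found in~\cite{Ellis,KS}.

\subsection{The main results}
Our first result solves the Erd\H{o}s--S\'os problem for asymptotically all
pairs $(k,t)$ covered by the theorem of Frankl and F\"uredi, with $n$ only
linear in $k$.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $C_\eps$ such that the following holds for all
$t\ge1$, $k\ge(2+\eps)t$ and $n\ge C_\eps k$. Every $(t-1)$-avoiding family
$\F\subseteq\binom{[n]}k$ satisfies
\[
 |\F|\le\AK(n,k,t),
\]
with equality if and only if $\F$ is an optimal Frankl family.
\end{theorem}

In particular, if $k\ge(2+\eps)t$ and $k\ge k_0(\eps)$, then the bound
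$\binom{n-t}{k-t}$ holds for all $n\ge(t+1)(k-t+1)$. Indeed, for
$t\ge2C_\eps$ this condition implies $n\ge C_\eps k$, and the remaining cases
with $t<2C_\eps$ are covered by~\cite{EKR,EKL}. The threshold is optimal
already for $t$-intersecting families.

Theorem~\ref{thm:main} is deduced from a removal theorem, which makes no
assumption on the size of the family.

\begin{theorem}\label{thm:removal}
For every $\eps>0$ there are $\gamma>0$ and $C$ such that the following holds
for all $t\ge1$, $k\ge\max\{C,(2+\eps)t\}$ and $n\ge Ck$. Every
$(t-1)$-avoiding family $\F\subseteq\binom{[n]}k$ can be made $t$-intersecting
by deleting at most $e^{-\gamma k}\binom{n-t}{k-t}$ members.
\end{theorem}

\subsection{Proof strategy}
One ingredient of our proof resembles the approach of Person and Schweser~\cite{PS} to
$t$-intersecting families of hypertrees. They bound the ratio of consecutive
maximum star sizes at every depth, and set this decay against the cost of
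passing to a spread subfamily. This gives a threshold that does not depend
on~$t$. We make the same comparison at depths proportional to $k$. Each fixed
element shrinks a star by a factor $n/k$, while our spread subfamilies cost
only $(n/k)^{o(1)}$ per element. The intersection theorems applied
in~\cite{PS} do not hold for avoiding families.

The main step is to show that a large avoiding family is dense in some
$t$-star. Call a set a kernel if a spread subfamily lies above it. If the
subsets of a member that are close to kernels include a large Boolean interval
around size $t$, then the Frankl--R\"odl theorem produces the forbidden
intersection. We show that such an interval exists unless $t$ elements of a
typical member lie in many other members. This is where $k\ge(2+\eps)t$ is
needed. The argument is an approximate counterpart of the analysis of
intersection structures in~\cite{FF}, which rests on a theorem of Frankl and
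Katona~\cite{FK}. Inside dense stars we find exact intersections by an entropy
argument.

Section~\ref{sec:stars} collects estimates for stars and Frankl families.
Section~\ref{sec:methods} develops the tools that produce a prescribed
intersection, and Section~\ref{sec:large} finds the dense star. The two
theorems are proved in Sections~\ref{sec:removal} and~\ref{sec:main}.
Section~\ref{sec:remarks} discusses the limits of the result.

\subsection*{Statement on AI use}
The proofs and the text of this paper were produced by an AI system. They have
not been checked independently.

\section{Stars and Frankl families}\label{sec:stars}

\subsection{Conventions and the decay of star sizes}
Fix $0<\eps\le1$ and put
\[
 \ell=t-1,\qquad d=k-t,\qquad R=n/k,\qquad \omega=\log R .
\]
Both theorems are proved by considering a sequence of counterexamples.
Accordingly, in Sections~\ref{sec:stars}--\ref{sec:large} the triple $(n,k,t)$
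runs through a sequence with
\begin{equation}\label{eq:regime}
 k\ge(2+\eps)t,\qquad k\to\infty,\qquad R\to\infty .
\end{equation}
No relation between $k$ and $R$ is assumed. All sets and families depend on
the index of the sequence, asymptotic notation refers to this index, and
assertions are made for all sufficiently large indices. Since a worst case may
be chosen at each index, estimates are automatically uniform. In proofs by
contradiction we pass to subsequences freely.

For a family $\G$ and a set $X$, the \emph{star} and the \emph{link} at $X$ are
\[
 \G[X]=\{A\in\G:X\subseteq A\},\qquad \G(X)=\{A\setminus X:A\in\G[X]\}.
\]
We call $X$ the \emph{centre} of the star, and speak of a $t$-star if $|X|=t$.
We write $\G|V$ for the members contained in $V$, and $\partial_b\G$ for the
$b$-sets contained in some member. The \emph{density} of
$\G\subseteq\binom{[n]}a$ is $|\G|/\binom na$, and $\beta(\G)$ denotes the
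density of $\partial_\ell\G$.

A star with a $j$-element centre has at most $N_j=\binom{n-j}{k-j}$ members.
Put $N=N_t$. Then
\begin{equation}\label{eq:decay}
 N_{j+1}\le N_j/R\quad(0\le j<k),\qquad\text{and hence}\qquad N\ge R^d .
\end{equation}
We also use the elementary estimates
\begin{equation}\label{eq:binom}
 \binom nj\le\frac{k^j}{j!}R^j\le e^kR^j,\qquad
 \binom{n-w}j\ge e^{-o(k)}\binom nj\qquad(j\le k,\ w\le4k).
\end{equation}
Since $\binom ns\le(en/s)^s$ and $\binom nd\le\binom ns\binom n{d-s}$, we have
\begin{equation}\label{eq:small}
 \binom ns=e^{o(k)},\qquad \binom{n-w}{d-s}\ge e^{-o(k)}N
 \qquad(s\le k/\sqrt R,\ w\le4k).
\end{equation}

\subsection{Sets outside a Frankl family}

\begin{theorem}[Ahlswede and Khachatrian~\cite{AK}]\label{thm:ak}
Let $n>2k$. A $t$-intersecting family in $\binom{[n]}k$ has at most
$\AK(n,k,t)$ members, with equality only for optimal Frankl families. The
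family \eqref{eq:frankl} is optimal precisely when
\[
 (d+1)\Bigl(2+\frac{t-1}{r+1}\Bigr)\le n\le(d+1)\Bigl(2+\frac{t-1}{r}\Bigr),
\]
where the upper bound is omitted for $r=0$.
\end{theorem}

Thus an optimal family has $r\le t/(R-2)$, so $r\le k/R$ and $r\le t-1$. The
next lemma bounds the number of its members that are excluded by sets outside
it.

\begin{lemma}\label{lem:outside}
Let $\K$ be an optimal Frankl family and let $\F\not\subseteq\K$.
\begin{enumerate}
\item[(i)] If $\F$ is $t$-intersecting, then $|\K\setminus\F|\ge e^{-o(k)}N$.
\item[(ii)] If $\F$ is $\ell$-avoiding, then
$|\K\setminus\F|\ge e^{-o(k)}\beta(\F\setminus\K)N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Omega=[n]\setminus Z$. A set $A\in\F\setminus\K$ misses at least $r+1$
elements of $Z$. So there is $E\in\binom Z{t+r}$ with $|E\cap A|\le\ell$, and
$E\cup B\in\K$ for every $B\in\binom\Omega{d-r}$. For (i), take all $B$
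disjoint from $A$ and use \eqref{eq:small}.

For (ii), write $\beta=\beta(\F\setminus\K)$. For each
$L\in\partial_\ell(\F\setminus\K)$ choose $A\supseteq L$ in $\F\setminus\K$ and
a corresponding $E$, and put $a=\ell-|E\cap A|$ and $b=|L\setminus Z|$. Then
$b\ge\ell-|A\cap Z|\ge a-r$. There are $e^{o(k)}$ triples $(E,a,b)$. Keep only
the sets $L$, and the corresponding sets $A$, with the most popular triple.
As $\binom{|Z|}{\ell-b}\binom{|\Omega|}b\le\binom n\ell$, the sets
$L\setminus Z$ form a proportion $\beta'\ge e^{-o(k)}\beta$ of $\binom\Omega b$.

Consider the $a$-subsets of the sets $A\setminus Z$; note that
$a\le d-r\le|A\setminus Z|$. By double counting, their proportion in
$\binom\Omega a$ is at least $\beta'$ if $a\le b$, and at least
$\beta'/\binom n{a-b}$ if $a>b$. By \eqref{eq:small}, it is at least
$e^{-o(k)}\beta$ in both cases. Choose $X\in\binom\Omega a$ uniformly, and then
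$B\in\binom\Omega{d-r}$ uniformly subject to $B\supseteq X$. If $X$ lies in one
of our sets $A$, then $B\cap A=X$ with probability $e^{-o(k)}$, by
\eqref{eq:binom}. In that case $|(E\cup B)\cap A|=\ell$, so $E\cup B\notin\F$.
Since $B$ is uniformly distributed, (ii) follows from \eqref{eq:small}.
\end{proof}

\subsection{Nearly extremal intersecting families}
We need a weak stability version of Theorem~\ref{thm:ak} that is uniform
in~$t$. The proof uses the generating sets of~\cite{AK} and follows the outline
used for fixed $t$ in~\cite{EKL}.

\begin{proposition}\label{prop:stability}
Fix $\gamma>0$. Every $t$-intersecting family $\G\subseteq\binom{[n]}k$ with
$|\G|\ge\AK(n,k,t)-e^{-\gamma k}N$ is contained in an optimal Frankl family.
\end{proposition}

\begin{proof}
Put $\Delta=e^{-\gamma k}N$. Take a counterexample $\G$ of maximum size and,
subject to this, with $\sum_{A\in\G}\sum_{i\in A}i$ minimum. It is a maximal
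$t$-intersecting family.

\smallskip\noindent\emph{The family is shifted.}
Otherwise some shift, replacing $j$ by $i<j$ wherever the resulting set is not
already present, gives a $t$-intersecting family $\G'$ of the same size and
smaller sum. Then $\G'\subseteq\K$ for an optimal $\K$, and
$|\K\setminus\G'|\le\Delta$. Let $\K^*$ arise from $\K$ by exchanging $i$ and
$j$. We have $\G\subseteq\K\cup\K^*$, and neither family contains $\G$. So
$\{i,j\}=\{x,y\}$ with $x\in Z$ and $y\notin Z$.

Let $\mathcal V$ consist of the $(k-1)$-sets that avoid $x,y$ and have exactly
$t+r-1$ elements in $Z$. There are $V,V'\in\mathcal V$ with
$V\cup\{x\},V'\cup\{y\}\in\G$. Each member of $\mathcal V$ misses $r$ elements
of $Z\setminus\{x\}$, a set of size $t+2r-1\ge3r$. Hence, by \eqref{eq:small},
at least $e^{-o(k)}N$ sets $W\in\mathcal V$ satisfy
$|W\cap V|=|W\cap V'|=t-1$. For these, neither $W\cup\{x\}$ nor $W\cup\{y\}$ is
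in $\G$, so $W\cup\{x\}\in\K\setminus\G'$. This is a contradiction.

\smallskip\noindent\emph{The family depends on few elements.}
Let $\cJ$ consist of the sets of size at most $k$ all of whose $k$-element
supersets lie in $\G$. It is shifted, and it is $t$-intersecting because
$n\ge2k$. Call its minimal members \emph{generators}. Let $m$ be the largest
element of any generator, and let $\cX$ be the family of generators
containing~$m$. Put $s=\lfloor k/\sqrt R\rfloor$ and suppose that $m>t+s$.

Say that $E,E'\in\cX$ \emph{conflict} if $|E\cap E'|=t$. In that case
$E\cup E'=[m]$, since otherwise we could replace $m$ in $E$ by a smaller
element outside $E\cup E'$. So $|E|+|E'|=m+t$. Every $E\in\cX$ has a conflict,
as otherwise $E\setminus\{m\}\in\cJ$ by the maximality of $\G$. Hence $m\le2k$.

Give $E\in\cX$ the weight $w(E)=\binom{n-m}{k-|E|}$. There is no conflict among
the sets with $|E|>(m+t)/2$, nor among the sets that miss a given $i\in[m]$. A
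set with $|E|\le(m+t)/2$ misses a random $i\in[m]$ with probability at least
$(m-t)/(2m)\ge1/(2\sqrt R)$. So some conflict-free $\cY\subseteq\cX$ has
$w(\cY)\ge w(\cX)/(4\sqrt R)$. Let $\G'$ consist of the $k$-sets that contain a
generator outside $\cX$ or a set $E\setminus\{m\}$ with $E\in\cY$. This family
is $t$-intersecting.

As $\cJ$ is shifted, every $A\in\G\setminus\G'$ has $A\cap[m]\in\cX$. So
$|\G\setminus\G'|\le w(\cX)$. No set with $A\cap[m]=E\setminus\{m\}$ and
$E\in\cY$ lies in $\G$, so
\[
 |\G'\setminus\G|\ge(R-3)w(\cY)\ge2w(\cX)>0 .
\]
Thus $|\G'|>|\G|$, and $\G'$ lies in an optimal $\K$. Moreover
$|\G'\setminus\G|\le2(|\G'|-|\G|)\le2\Delta$, so $|\K\setminus\G|\le3\Delta$.
This contradicts Lemma~\ref{lem:outside}(i). Therefore $m\le t+s$.

\smallskip\noindent\emph{Divisibility.}
Membership in $\G$ depends only on the intersection with $[t+s]$. Since
$2r\le s$, the same holds for some optimal Frankl family. By
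Theorem~\ref{thm:ak}, $\AK(n,k,t)-|\G|$ is therefore positive and an integer
combination of the numbers $b_i=\binom{y+d}{d-i}$, $0\le i\le s$, where
$y=n-k-s$. We have
\[
 b_i=b_0\binom di\Big/\binom{y+i}i,\qquad
 \binom{y+i}i\binom{y+s}{s-i}=\binom{y+s}s\binom si ,
\]
and $\binom si$ divides $\operatorname{lcm}(1,\dots,s)=e^{O(s)}$. So every $b_i$
is an integer multiple of $b_0/q$, where
$q=\binom{y+s}s\operatorname{lcm}(1,\dots,s)$. By \eqref{eq:small}, we get
$\AK(n,k,t)-|\G|\ge b_0/q\ge e^{-o(k)}N>\Delta$, a contradiction.
\end{proof}

\section{Intersection methods}\label{sec:methods}

\subsection{Notation and quoted theorems}
A \emph{$\theta$-random} set contains each element independently with
probability $\theta$; its law is $\mu_\theta$. A nonempty family $\cP$ is
\emph{$w$-spread} if $|\cP[X]|\le w^{-|X|}|\cP|$ for all $X$. As
in~\cite{KZ}, we find spread families by choosing $X$ to maximize
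$|\cP[X]|w^{|X|}$; the link at such an $X$ is $w$-spread. The \emph{traces} of
$\cP$ on $D$ are the sets $P\cap D$ with $P\in\cP$, and $\cP$ \emph{shatters}
$D$ if every subset of $D$ is a trace. Two families \emph{realize} $i$ if a
member of one meets a member of the other in exactly $i$ elements.

\begin{theorem}\label{thm:tools}
The following statements hold.
\begin{enumerate}
\item[(a)] \textup{(Bollob\'as and Thomason~\cite{BT})} If
$\cP\subseteq\binom{[n]}a$ has density $\alpha$ and $b\le a$, then
$\partial_b\cP$ has density at least $\alpha^{b/a}$.
\item[(b)] \textup{(Pajor~\cite{Pajor})} A family $\cP$ shatters at least
$|\cP|$ sets.
\item[(c)] \textup{(Frankl's random walk bound; see~\cite{FLST})} If
$|U\cap U'|\ge u$ for all $U\in\mathcal U$ and $U'\in\mathcal U'$, and
$\theta<1/2$, then
$\min\{\mu_\theta(\mathcal U),\mu_\theta(\mathcal U')\}\le(\theta/(1-\theta))^u$.
\item[(d)] \textup{(Frankl and R\"odl~\cite{FR})} There is an absolute constant
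$0<\delta\le1/200$ such that, for all $m\ge1$, any two families of at least
$2^{(1-2\delta)m}$ subsets of $[m]$ realize every integer $i$ with
$\lfloor m/200\rfloor\le i\le m/3$.
\end{enumerate}
\end{theorem}

In~\cite{FR}, part (d) is stated for $\eta m\le i\le(1/2-\eta)m$ with any fixed
$\eta$. We take $\eta=1/400$, and make $\delta$ so small that both families are
the whole power set when $m$ is bounded. This $\delta$ is fixed from now on.

\subsection{Random restrictions and kernels}

\begin{lemma}\label{lem:rich}
Let $D$ be an $m$-set and $0<\theta\le1/4$. Call
$\Omega\subseteq[n]\setminus D$ \emph{rich} for $\cP$ if $\cP|(D\cup\Omega)$ has
at least $2^{(1-\delta)m}$ traces on $D$. Suppose that, for each of two
families $\cP,\cP'$, a $\theta$-random $\Omega$ is rich with probability greater
than $(2\theta)^{\delta m}$. Then $\cP$ and $\cP'$ realize every integer $i$
with $\lfloor m/100\rfloor\le i\le m/3$.
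\end{lemma}

\begin{proof}
By Theorem~\ref{thm:tools}(c) with $u=\lfloor\delta m\rfloor+1$, there are sets
$\Omega,\Omega'$, rich for $\cP,\cP'$ respectively, such that
$I=\Omega\cap\Omega'$ has at most $\delta m$ elements. For some
$I_1\subseteq I$, the members of $\cP|(D\cup\Omega)$ with trace $I_1$ on $I$
have at least $2^{(1-2\delta)m}$ traces on $D$. Choose $I_2$ in the same way for
$\cP'$. Now apply Theorem~\ref{thm:tools}(d) to the integer $i-|I_1\cap I_2|$.
\end{proof}

We call $B$ a \emph{kernel} of $\F\subseteq\binom{[n]}k$ if there is a nonempty
$\cP\subseteq\F(B)$ with
\begin{equation}\label{eq:kernel}
 |\cP[X]|\le4^k\omega^{-|X|}|\cP|\qquad\text{for all }X .
\end{equation}
The next lemma turns approximate information about kernels into an exact
intersection.

\begin{lemma}\label{lem:window}
Let $S,S',Q$ have size at most $k$, with $Q\cap(S\cup S')=\varnothing$ and
$|Q|\ge\alpha k$ for a fixed $\alpha>0$. Suppose that
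$\ell=|S\cap S'|+|Q|/4+o(k)$, and that for every $U\subseteq Q$ each of
$S\cup U$ and $S'\cup U$ differs from a kernel of $\F$ in $o(k)$ elements. Then
$\F$ is not $\ell$-avoiding.
\end{lemma}

\begin{proof}
Put $J=S\cup S'\cup Q$ and $x=\lceil6k/\log_2\omega\rceil=o(k)$. Fix
$U\subseteq Q$, a kernel $B$ close to $S\cup U$, and $\cP$ as in
\eqref{eq:kernel}. For a uniform $P\in\cP$, any $W$ with $|W|\le3k$, and
$i\ge0$, the union bound gives
\[
 \Pr(|P\cap W|\ge x+i)\le32^k\omega^{-x-i}\le\omega^{-i}/2 .
\]
Let $P,P'$ be independent uniform members of $\cP$, each conditioned to have
fewer than $x$ elements in $J$. Then $\Pr(|P\cap P'|\ge x+i)\le\omega^{-i}$. So
$A=B\cup P$ and $A'=B\cup P'$ satisfy
$\E\,4^{|(A\cap A')\setminus J|}=e^{o(k)}$.

Let $\Omega$ be $\frac14$-random. The random variable
$\E_A\bigl[4^{|A\setminus J|}\mathbf 1(A\setminus J\subseteq\Omega)\bigr]$ has
mean one and second moment $e^{o(k)}$. Hence, with probability $e^{-o(k)}$,
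there is $A\in\F$ such that $A\setminus J\subseteq\Omega$ and $A\cap J$ differs
from $S\cup U$ in $o(k)$ elements.

Now let $U$ be uniformly random too. There are $e^{o(k)}$ possible traces of
these sets $A$ on $S\cup S'$. So we may prescribe one trace $S_1$ and keep the
probability $e^{-o(k)}$. With probability $e^{-o(k)}$, the set $\Omega$ then
works for $e^{-o(k)}2^{|Q|}$ choices of $U$, and each trace on $Q$ serves only
$e^{o(k)}$ of them. Such an $\Omega$ is rich, with $D=Q$, for
\[
 \{A\setminus S_1:A\in\F,\ A\cap(S\cup S')=S_1\}.
\]
Starting from $S'$ we get a trace $S_1'$ in the same way. Since
$|S_1\cap S_1'|=|S\cap S'|+o(k)$, Lemma~\ref{lem:rich} applies with
$i=\ell-|S_1\cap S_1'|=|Q|/4+o(k)$.
\end{proof}

\subsection{Dense families with many disjoint pairs}
The following proposition produces small intersections, for which no error of
order $o(k)$ can be absorbed.

\begin{proposition}\label{prop:dense}
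Let $\cP\subseteq\binom{[n]}a$ and $\cP'\subseteq\binom{[n]}{a'}$ have density
$e^{-o(k)}$, where $a,a'=d-o(k)$. Suppose that some bijection from $\cP$ to
$\cP'$ maps every set to a set disjoint from it. If $1\le j=o(k)$, then $\cP$
and $\cP'$ realize $j$.
\end{proposition}

\begin{proof}
Put $p=d/n$. Let $\nu$ be the law of a pair of disjoint sets $(P,P')$ in which
each element independently lies in $P$ with probability $p$ and in $P'$ with
probability $p$. Below, $\KL$ denotes relative entropy with respect to the
corresponding marginal or conditional law under $\nu$. Consider the couplings
of the uniform distributions on $\cP$ and $\cP'$ that are supported on disjoint
pairs. One exists by assumption. Let $\pi$ be one that minimizes $\KL(P,P')$.
Note that $\KL(P)=-\log\mu_p(\cP)=o(k)$, and likewise $\KL(P')=o(k)$.

\smallskip\noindent\emph{The coupling has small relative entropy.}
Let $V$ consist of $P$ and a $\frac12$-random subset of
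$[n]\setminus(P\cup P')$, under both $\pi$ and $\nu$. We claim that
\begin{equation}\label{eq:contraction}
 \KL(V\mid P)\le\tfrac14\KL(P'\mid P).
\end{equation}
Under $\nu$ and given $P$, the set $P'$ is $q$-random in $[n]\setminus P$,
where $q=p/(1-p)\to0$. An element outside $P$ that lies in $P'$ with
probability $x$ lies outside $V$ with probability $(1+x)/2$. The binary
relative entropy $\operatorname{kl}$ satisfies
\[
 \operatorname{kl}\Bigl(\frac{1+x}2,\frac{1+q}2\Bigr)
 \le\frac{(x-q)^2}{1-q^2}\le\frac14\operatorname{kl}(x,q)\qquad(0\le x\le1).
\]
The first step is the $\chi^2$ bound. For the second, $\operatorname{kl}(x,q)$
is at least $(x-q)^2/(2\sqrt q)$ if $x\le\sqrt q$, and at least
$x(\frac12\log(1/q)-1)$ otherwise. Expand $\KL(V\mid P)$ element by element by
the chain rule. By convexity, no term decreases if we condition on the earlier
coordinates of $P'$ instead of those of $V$. The displayed inequality then
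gives \eqref{eq:contraction}. By symmetry, it also holds with $P$ and $P'$
exchanged.

Sample $V$ under $\pi$, and then sample $P$ and $P'$ independently given $V$.
This is another admissible coupling. Under $\nu$, the sets $P$ and $P'$ are
independent given $V$. So the minimality of $\pi$ gives
\[
 \KL(P,P')\le\KL(P,V)+\KL(P',V)-\KL(V)
 \le\KL(P)+\KL(P')+\tfrac12\KL(P,P').
\]
Hence $\KL(P,P')=o(k)$.

\smallskip\noindent\emph{A common set with many traces.}
Sample $(P,P')$ from $\pi$ and put $\sigma=100j/(n-a-a')$. Place each remaining
element independently in $D$, $\Omega$ or $\Omega'$, with probabilities
$\sigma$, $(1-\sigma)/2$ and $(1-\sigma)/2$. Put $W=P\cup\Omega\cup D$ and
$W'=P'\cup\Omega'\cup D$, so that $W\cap W'=D$. Under $\nu$ and given $W$, the
set $P$ is $\rho$-random in $W$ for some $\rho\in[p,2p]$ not depending on $W$.
Let $e^{-\Lambda(W)}$ be the probability that a $\rho$-random subset of $W$ is
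in $\cP$. Under $\pi$ we have $\E\Lambda(W)\le\KL(P\mid W)\le\KL(P,P')=o(k)$.

Fix $W$. For $X\subseteq W$, let $2^{|X|-f(X)}$ be the number of traces of
$\cP|W$ on $X$. Adding an element to $X$ increases $f$ by a number in $[0,1]$.
Let $D_0$ be a $2\rho$-random subset of $W$. A uniform subset of $D_0$ is
$\rho$-random in $W$. So, for $0<\lambda\le1/2$,
\[
 e^{-\Lambda(W)}\le\E\,2^{-f(D_0)}\le\E\,e^{-\lambda f(D_0)}
 \le\exp\bigl(-\lambda\,\E f(D_0)+2\rho|W|\lambda^2\bigr).
\]
The last step holds because the martingale differences obtained by exposing
$D_0$ one element at a time are bounded by $1$ and have variance at most
$2\rho$. We have $\rho|W|\le2k$. Averaging over $W$ and letting $\lambda$ tend
to zero slowly gives $\E f(D_0)=o(k)$.

Put $\sigma'=2\sigma/(1+\sigma)$, and let $D_1$ be a $\sigma'/(2\rho)$-random
subset of $D_0$; here $\sigma'/(2\rho)=O(j/k)$. Shearer's
inequality~\cite{CGFS}, applied to a uniform trace on $D_0$, gives
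\[
 \E f(D_1)\le\frac{\sigma'}{2\rho}\,\E f(D_0)=o(j).
\]
Given $(P,P',W)$, the set $D$ has the law of $D_1\setminus P$. So
$\E f(D)=o(j)$, and the same argument applies to $\cP'|W'$. By Chebyshev's
inequality, $50j\le|D|\le150j$ with probability at least $24/25$. Hence, for
some outcome with $|D|$ in this range, both $\cP|W$ and $\cP'|W'$ have at least
$2^{(1-\delta)|D|}$ traces on $D$. By Theorem~\ref{thm:tools}(d), they
realize~$j$.
\end{proof}

\section{Large stars in avoiding families}\label{sec:large}

The aim of this section is the following statement.

\begin{proposition}\label{prop:star}
Let $\G\subseteq\binom{[n]}k$ be nonempty and $\ell$-avoiding, with
$|\G|\ge e^{-o(k)}\beta(\G)N$. Then $|\G[T]|\ge e^{-o(k)}N$ for some
$t$-set~$T$.
\end{proposition}

We first find a star at the larger cost $R^{o(k)}$. We then reduce the cost by
comparing the shadows of different stars.

\subsection{The degrees inside a typical member}
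For a set $B$ contained in a member of $\G$, put $g(B)=|\G[B]|$ and
$h(B)=\log_R(|\G|/g(B))$. The function $h$ is nondecreasing, and
$h(\varnothing)=0$.

\begin{lemma}\label{lem:typical}
Every nonempty $\G\subseteq\binom{[n]}k$ has a member $A$ such that, for all
pairwise disjoint $B,X,Y\subseteq A$:
\begin{enumerate}
\item[(i)] $h(B\cup X)\le h(B)+|X|+o(k)$;
\item[(ii)] $h(B\cup X\cup Y)+h(B)\le h(B\cup X)+h(B\cup Y)+o(k)$;
\item[(iii)] some kernel $B^+$ of $\G$ with $B\subseteq B^+\subseteq A$ has
$h(B^+)\le h(B)+o(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that $B\subseteq A$ is \emph{closed in $A$} if
$g(B\cup X)\le\omega^{-|X|}g(B)$ for all $X\subseteq A\setminus B$. Let $c(B)$
be the number of members in which $B$ is closed. For $A\in\G$ consider the
following sums over disjoint subsets of $A$:
\[
 \sum_{B,X}\frac{g(B)R^{-|X|}}{g(B\cup X)},\qquad
 \sum_{B,X,Y}\frac{g(B\cup X)g(B\cup Y)}{g(B)g(B\cup X\cup Y)},\qquad
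 \sum_{B\text{ closed in }A}\frac{g(B)}{c(B)} .
\]
Summing over subsets of $[n]$, with $X$ disjoint from $B$, we have
$\sum_Bg(B)=2^k|\G|$, $\sum_Xg(B\cup X)\le2^kg(B)$ and $\sum_XR^{-|X|}\le e^k$.
So the averages of the three sums over $A\in\G$ are at most $(2e)^k$, $8^k$ and
$2^k$. Choose $A$ for which each sum is at most four times this bound. Since
$R\to\infty$, parts (i) and (ii) follow.

If $B$ is closed in $A$, then $c(B)\ge4^{-k}g(B)$. So the family of sets
$A'\setminus B$ with $B$ closed in $A'$ satisfies \eqref{eq:kernel}, and $B$ is
a kernel. For (iii), let $B^+$ maximize $g(B^+)\omega^{|B^+|}$ subject to
$B\subseteq B^+\subseteq A$. It is closed in $A$, and
$h(B^+)-h(B)\le k\log_R\omega=o(k)$.
\end{proof}

\subsection{A first star}

\begin{proposition}\label{prop:rough}
If $\G$ is $\ell$-avoiding and $|\G|\ge R^{-o(k)}N$, then
$|\G[T]|\ge R^{-o(k)}|\G|$ for some $t$-set $T$.
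\end{proposition}

\begin{proof}
Suppose that, along a subsequence, every $t$-star has at most $R^{-c_0k}|\G|$
members, for a fixed $c_0>0$. Take $A$ from Lemma~\ref{lem:typical}.

\smallskip\noindent\emph{Step 1: the limit object.}
Take all limits along a nonprincipal ultrafilter on the indices of this
subsequence. Consider all sequences $B$ of subsets of $A$, put
$\mu(B)=\lim|B|/k$, and identify $B$ with $B'$ if $\mu(B\triangle B')=0$. The
result is the measure algebra of an atomless probability space, namely a Loeb
space; see~\cite{ES}. We call its elements sets. In such an algebra, every
family directed by inclusion, upwards or downwards, has a supremum or infimum,
which is a limit in measure of its members. Any two nested sets are joined by a
chain whose measures take all intermediate values.

We also write $h$ for $\lim h/k$, and put $h(W\mid B)=h(B\cup W)-h(B)$. By
Lemma~\ref{lem:typical}, the limit is well defined and submodular, and
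$0\le h(W\mid B)\le\mu(W)$. So $h(W\mid B)$ is subadditive in $W$ and
nonincreasing in $B$. With $\tau=\lim t/k$, \eqref{eq:regime} and
\eqref{eq:decay} give
\[
 \tau<1/2,\qquad h(A)\ge1-\tau .
\]
Our assumption says that no set of measure at least $\tau$ has $h=0$.

Let $\cl(B)$ be the largest $W$ with $h(W\mid B)=0$. This is a closure
operator. Its closed sets, which we call \emph{flats}, are therefore closed
under intersection. By Lemma~\ref{lem:typical}(iii), every flat is represented
by a sequence of kernels.

\smallskip\noindent\emph{Step 2: a family of flats.}
Put $\eta=(1-2\tau)/4$. At each index choose $X\subseteq A$ maximizing
$h(X)-\eta|X|$, and put $Y=A\setminus X$. In the limit,
$\mu(X)\ge h(X)\ge1-\tau-\eta$. Hence
\begin{equation}\label{eq:slack}
 \mu(X)\ge\mu(Y)+2\eta,\qquad 1-\tau\ge\mu(Y)+3\eta .
\end{equation}
For $U'\subseteq U\subseteq X$ we have
$h(U'\mid X\setminus U)\ge h(U'\mid X\setminus U')\ge\eta\mu(U')$. So
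$\cl(X\setminus U)$ is disjoint from $U$. Define
\[
 \Gamma(U)=Y\setminus\cl(X\setminus U),\qquad
 \psi(U)=\inf\ \bigl(\Gamma(U_1)\cup\dots\cup\Gamma(U_q)\bigr),
\]
where the infimum is over all finite partitions $U=U_1\cup\dots\cup U_q$, with
$q\ge1$ and empty parts allowed. The map $\Gamma$ is monotone, so these unions
decrease under refinement. It follows that $\psi(U)\subseteq\Gamma(U)$ and
$\psi(U\cup U')=\psi(U)\cup\psi(U')$. The complement of
$U\cup\bigcup_i\Gamma(U_i)$ is the flat $\bigcap_i\cl(X\setminus U_i)$.
Therefore
\begin{equation}\label{eq:flats}
 \text{$A\setminus(U\cup\Gamma(U))$ is a flat, and
 $A\setminus(U\cup\psi(U))$ is a limit of flats.}
\end{equation}

We will twice use the following observation. Given $U\subseteq X$,
$W\subseteq Y$ and $\kappa>0$, there is $U'\subseteq U$ such that
\begin{equation}\label{eq:greedy}
 \kappa\mu(U')\le\mu(W),\qquad
 \mu\bigl((W\setminus\Gamma(U'))\cap\Gamma(V)\bigr)\le\kappa\mu(V)
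 \quad\text{for all }V\subseteq U .
\end{equation}
Indeed, by Zorn's lemma we may take $U'$ maximal subject to
$\mu(W\cap\Gamma(U'))\ge\kappa\mu(U')$. A set $V$ violating
\eqref{eq:greedy} could be added to $U'$.

\smallskip\noindent\emph{Step 3: small covers.}
If $\psi$ were the neighbourhood map of a finite bipartite graph, we could
cover a set $W\subseteq\psi(U)$ using one vertex of $U$ for each vertex of $W$.
We prove the following substitute.

\smallskip\noindent\textbf{Claim.}
\emph{If $U\subseteq X$, $W\subseteq\psi(U)$ and $0<\kappa<1$, then
$W\subseteq\Gamma(U')$ for some $U'\subseteq U$ with
$\mu(U')\le\mu(W)/\kappa$.}

\smallskip
Take $U'$ from \eqref{eq:greedy} and put $W'=W\setminus\Gamma(U')$. Let
$P(\lambda,q)$ be the statement that every $V\subseteq U$ has a partition into
$q$ parts $V_i$ with $\mu(W'\cap\bigcup_i\Gamma(V_i))\le\lambda\mu(V)$. Then
$P(\kappa,1)$ holds. Choose $0<c<1/4$ such that the binary entropy of $2c$ is
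less than $1-\kappa$. We show that, for $\lambda\le\kappa$,
\begin{equation}\label{eq:improve}
 P(\lambda,q)\quad\text{implies}\quad P\bigl((1-c)\lambda,\,2q^2+q\bigr).
\end{equation}
Iterating gives $W'\cap\psi(U)=\varnothing$, so $W'=\varnothing$, as claimed.

Fix $V\subseteq U$; we may assume $\mu(V)>0$. Take its partition from
$P(\lambda,q)$ and put $W_0=W'\cap\bigcup_i\Gamma(V_i)$, so that
$\mu(W_0)\le\kappa\mu(V)$. For $V'\subseteq V$, refine the partition of $V'$
given by $P(\lambda,q)$ by that of $V$. We obtain $q^2$ parts $V'_i$ and a set
$\phi\subseteq W_0$ with
\begin{equation}\label{eq:witness}
 \mu(\phi)\le\lambda\mu(V'),\qquad
 h(W'\setminus\phi\mid X\setminus V_i')=0\quad\text{for all }i .
\end{equation}
Now fix representing sequences for $V$, $W'$ and $W_0$. At each index, and for
each $V'\subseteq V$, choose a partition into $q^2$ parts and a set
$\phi=\phi(V')\subseteq W_0$ minimizing the error
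\[
 \max\{0,|\phi|-\lambda|V'|\}+\sum_ih(W'\setminus\phi\mid X\setminus V_i').
\]
The largest of these errors, divided by $k$, has limit zero. To see this, apply
\eqref{eq:witness} to the sequence of worst sets $V'$.

At least $2^{|V|-|W_0|}$ subsets of $V$ receive the same $\phi$. By the choice
of $c$, for a set of indices in the ultrafilter this exceeds the size of a
Hamming ball of radius $2c|V|$. So two of these subsets, $V'$ and $V''$,
satisfy $|V''\setminus V'|\ge c|V|$. Pass to the limit again. Then $V'\cup V''$
splits into $2q^2$ parts whose images under $\Gamma$ meet $W'$ only inside
$\phi$, and $\mu(\phi)\le\lambda\mu(V')$. The rest of $V$ has measure at most
$(1-c)\mu(V)-\mu(V')$. Applying $P(\lambda,q)$ to it proves
\eqref{eq:improve}, and hence the claim.

\smallskip\noindent\emph{Step 4: a set that can be varied freely.}
Apply \eqref{eq:greedy} to $X$, $Y$ and $\kappa=1/\eta$. We get
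$U_0\subseteq X$ with
\begin{equation}\label{eq:lipschitz}
 \mu(U_0)\le\eta,\qquad
 \mu(\psi(V)\setminus\Gamma(U_0))\le\mu(V)/\eta\quad\text{for all }V\subseteq X.
\end{equation}
Let $M$ be a large integer, and split $X\setminus U_0$ into sets
$Q_1,\dots,Q_M$ of equal measure. The sets
$\psi(Q_i)\setminus\psi(X\setminus Q_i)$ are pairwise disjoint subsets of $Y$.
So for some $i$ this set has measure at most $\mu(Y)/M$, which is less than
$\mu(Q_i)$ by \eqref{eq:slack}. By the claim, with $\kappa$ close to one, it
lies in $\Gamma(U_1)$ for some $U_1\subseteq Q_i$ with $\mu(U_1)<\mu(Q_i)$.

The set $(\psi(Q_i)\cap\psi(X\setminus Q_i))\setminus\Gamma(U_0)$ has measure
at most $1/(M\eta)$. By the claim, it lies in $\Gamma(U_2)$ for some
$U_2\subseteq X\setminus Q_i$ with $\mu(U_2)\le2/(M\eta)$. Choose $M$ so that
$1/M+2/(M\eta)\le\eta$, and put $U=U_0\cup U_1\cup U_2$ and $Z=U\cup\Gamma(U)$.
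Every $Q\subseteq Q_i\setminus U_1$ satisfies
\begin{equation}\label{eq:free}
 Q\cap Z=\varnothing,\qquad \psi(Q)\subseteq Z,\qquad
 \mu(Z\cup Q)\le\mu(Y)+2\eta<1-\tau .
\end{equation}

\smallskip\noindent\emph{Step 5: the case $\mu(X\cup\psi(X))>1-\tau$.}
Choose $Q$ as in \eqref{eq:free}, with $\mu(Q)>0$ and
$\mu(X\cup\psi(X))\ge1-\tau+\mu(Q)/4$. Let $V$ increase from $\varnothing$ to
$X\setminus Q$ along a chain. By \eqref{eq:lipschitz}, the measure of
$Z\cup Q\cup V\cup\psi(V)$ is a continuous function of $\mu(V)$. It starts below
$1-\tau$ and ends at $\mu(X\cup\psi(X))$ or above. So for some $V$ the
complement $S$ of this set has measure $\tau-\mu(Q)/4$.

For $Q'\subseteq Q$ put $V'=V\cup(Q\setminus Q')$. By \eqref{eq:free}, the set
$S\cup Q'$ is the complement of $Z\cup V'\cup\psi(V')$. By \eqref{eq:flats}, it
is a limit of flats. Fix disjoint representatives of $S$ and $Q$, and at each
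index choose the $Q'$ for which $S\cup Q'$ is farthest from every kernel. This
distance, divided by $k$, has limit zero. Along a suitable subsequence,
Lemma~\ref{lem:window} therefore applies with $S'=S$. This is a contradiction.

\smallskip\noindent\emph{Step 6: the case $\mu(X\cup\psi(X))\le1-\tau$.}
Now $S=Y\setminus\psi(X)$ has measure at least $\tau$. It is a limit of sets
$S'=Y\setminus\bigcup_i\Gamma(X_i)$, where $X_1,\dots,X_q$ partition $X$. These
satisfy $h(S'\mid X\setminus X_i)=0$ for all $i$. In particular
$h(S\mid X)=0$, and so
\[
 1-\tau\le h(A)\le h(X)+\mu(\psi(X))\le\mu(X)+\mu(\psi(X))\le1-\tau .
\]
Thus $h(X)=\mu(X)$, which forces $h(X_i\mid X\setminus X_i)=\mu(X_i)$. By
submodularity,
\[
 h(X)-h(S')=h(X\mid S')\ge\sum_ih\bigl(X_i\mid S'\cup(X\setminus X_i)\bigr)
 =\sum_i\mu(X_i)=h(X).
\]
So $h(S')=0$, and hence $h(S)=0$. This contradicts our assumption.
\end{proof}

\subsection{Comparing centres}
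Put $b=\lfloor(1-\eps/3)d\rfloor$. Since $\ell\le d/(1+\eps)\le(1-\eps/2)d$, we
have $b-\ell\ge\eps k/13$. Call a member $P$ of $\cP\subseteq\binom{[n]}d$
\emph{regular} if
\[
 |\cP[X]|\ge\frac{|\cP|}{2k\binom n{|X|}}\qquad\text{for all }X\subseteq P .
\]
By a union bound, at least half of the members are regular. The next lemma
shows that two stars with overlapping links have nearly the same centre.

\begin{lemma}\label{lem:close}
Let $\F$ be $\ell$-avoiding, let $T,T'$ be $t$-sets, and let
$\cP\subseteq\F(T)$ and $\cP'\subseteq\F(T')$ have at least $R^{-o(k)}N$
members. If regular members $P\in\cP$ and $P'\in\cP'$ satisfy
$|P\cap P'|\ge b$, then $|T\cap T'|=t-o(k)$.
\end{lemma}

\begin{proof}
For $X\subseteq P$, choose $E$ disjoint from $X$ to maximize
$|\cP[X\cup E]|\omega^{|E|}$. Then $T\cup X\cup E$ is a kernel of $\F$.
Regularity, \eqref{eq:binom} and the decay \eqref{eq:decay} give
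\[
 R^{-|X|-o(k)}N\le|\cP[X]|\le\omega^{|E|}N_{t+|X|+|E|}
 \le(\omega/R)^{|E|}R^{-|X|}N .
\]
Hence $|E|=o(k)$. The same holds for $T'$ and the subsets of $P'$.

Suppose that $\ell-|T\cap T'|\ge\alpha k$ along a subsequence, for a fixed
$0<\alpha\le\eps/14$. Choose disjoint $Q,X\subseteq P\cap P'$ with
$|Q|=\lceil\alpha k\rceil$ and $|X|=\ell-|T\cap T'|-\lfloor|Q|/4\rfloor$. Then
Lemma~\ref{lem:window}, with $S=T\cup X$ and $S'=T'\cup X$, gives a
contradiction.
\end{proof}

The second lemma will show that few centres can be close to each other.

\begin{lemma}\label{lem:few}
Let $1\le K=o(\log R)$. Let $\G$ be $\ell$-avoiding and covered by $u\ge1$
stars with $t$-element centres, where $|\G|\ge ue^{-Kk}N$. Suppose that all
members contain a set $S_0$ with $0\le t-|S_0|=o(k)$. Then
$|\G[T]|\ge e^{-o(Kk)}|\G|$ for some $t$-set $T$.
\end{lemma}

\begin{proof}
Put $\theta=e^{-10K/\delta}=R^{-o(1)}$. Define nondecreasing weights by
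\[
 w_s=\theta^{-2}\min\{k/(t-s),\omega^2\}\quad(s<t),\qquad
 w_s=\theta^{-2}\omega^2\quad(s\ge t).
\]
With $t_0=t-|S_0|$, we have
$\Pi:=\prod_{|S_0|\le s<t}w_s\le\theta^{-2t_0}k^{t_0}/t_0!=e^{o(Kk)}$. Choose
$S\supseteq S_0$ maximizing $|\G[S]|\prod_{|S_0|\le s<|S|}w_s$.

Suppose first that $|S|=t+x$ with $x\ge0$. By \eqref{eq:decay},
\[
 e^{-Kk}N\le|\G|\le\Pi w_t^x|\G[S]|\le\Pi(w_t/R)^xN .
\]
Since $w_t=R^{o(1)}$, this gives $x\log R=O(Kk)$ and $w_t^x=e^{o(Kk)}$. So any
$t$-subset of $S$ works.

Now let $t'=t-|S|\ge1$, so that $|\G[S]|\ge|\G|/\Pi$. If $t'\le k/\omega^2$,
then $\binom n{t'}=e^{o(k)}$, and the most popular extension of $S$ to a $t$-set
works. We show that $t'>k/\omega^2$ is impossible.

In that case $\cP=\G(S)$ is $(d+t')$-uniform, $(t'-1)$-avoiding and
$(\theta^{-2}k/t')$-spread. Let $V$ be $\theta$-random. For independent uniform
$P,P'\in\cP$,
\[
 \frac{\E\bigl|\cP|V\bigr|^2}{(\E\bigl|\cP|V\bigr|)^2}
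 =\E\,\theta^{-|P\cap P'|}\le(1+\theta t'/k)^k\le e^{t'} .
\]
By the Paley--Zygmund inequality, with probability at least $e^{-t'}/4$ the
family $\cP|V$ has at least $\theta^{d+t'}|\cP|/2$ members. Call such a $V$
\emph{good}. A proportion at least $1/u$ of these members come from one of the
$u$ stars. Deleting its centre leaves distinct sets of size at most $d$. By
Theorem~\ref{thm:tools}(b) and \eqref{eq:decay}, for good $V$ the family
$\cP|V$ shatters at least
\begin{equation}\label{eq:shattered}
 \theta^{d+t'}e^{-Kk}R^d/(2\Pi)
\end{equation}
sets of size at most $d$.

Put $m=4t'=o(k)$. If $\cP|V$ shatters an $m$-set $D$, then $D\subseteq V$ and
$V\setminus D$ is rich. Since $\cP$ is $(t'-1)$-avoiding, Lemma~\ref{lem:rich}
shows that this has probability at most $\theta^m(2\theta)^{\delta m}$. So for
some good $V$ the shattered $m$-sets have density at most $y^m$, where
$y=4\theta^{1+\delta}$. Subsets of shattered sets are shattered. By
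Theorem~\ref{thm:tools}(a), the shattered $j$-sets therefore have density at
most $y^j$ for all $j\ge m$. As $y=R^{-o(1)}$, \eqref{eq:binom} shows that the
number of shattered sets of size at most $d$ is at most
\[
 \sum_{j<m}\binom nj+\sum_{m\le j\le d}y^j\binom nj\le e^k(yR)^d .
\]
Comparing this with \eqref{eq:shattered} gives
$\theta^{-(\delta d-t')}\le2\Pi e^{Kk}(4e)^k\le e^{4Kk}$. Since $d\ge k/2$, the
left-hand side is at least $e^{(5-o(1))Kk}$, a contradiction.
\end{proof}

\subsection{A dense star}

\begin{lemma}\label{lem:shadow}
Let $\G$ be $\ell$-avoiding with $|\G|\ge R^{-o(k)}N$, and let $\alpha N$ be the
size of its largest $t$-star. Then
$|\G|\le e^{o(k)}\alpha^{\eps/4}\beta(\G)N$.
\end{lemma}

\begin{proof}
Repeatedly remove a largest $t$-star of the remaining family, until at least
half of $\G$ has been removed. Call the removed stars \emph{pieces}. By
Proposition~\ref{prop:rough}, each has at least $R^{-o(k)}N$ members. For some
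$j\ge1$, the pieces with sizes in $(2^{-j}N,2^{1-j}N]$ contain at least
$|\G|/(4j^2)$ members in total. Keep only these pieces, and let $u$ be their
number. Put $\alpha_0=2^{-j}\le\alpha$ and $K=\max\{1,j/k\}=o(\log R)$.

By the greedy choice, every $t$-set lies in at most $2\alpha_0N$ members of the
union of the pieces. Suppose that a set of size $t-o(k)$ lies in the centres of
$v\ge1$ pieces. Lemma~\ref{lem:few}, applied to the union of these pieces, gives
$e^{-o(Kk)}v\alpha_0N\le2\alpha_0N$. So $v\le e^{o(Kk)}$.

For each piece, take its link at the centre, and consider the $b$-subsets of
the regular members of this link. By Theorem~\ref{thm:tools}(a), they have
density at least $e^{-o(k)}\alpha_0^{1-\eps/3}$. By Lemma~\ref{lem:close}, there
is $s=t-o(k)$ such that any two pieces sharing one of these $b$-sets have
centres with at least $s$ common elements. Hence each $b$-set arises from at
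most $\binom ts e^{o(Kk)}=e^{o(Kk)}$ pieces. All these $b$-sets lie in
$\partial_b\G$, whose density is at most $\beta(\G)$. Thus
$u\alpha_0^{1-\eps/3}\le e^{o(Kk)}\beta(\G)$, and
\[
 |\G|\le8j^2u\alpha_0N\le e^{o(Kk)}\alpha_0^{\eps/3}\beta(\G)N .
\]
The lemma follows because $e^{o(Kk)}\le e^{o(k)}\alpha_0^{-o(1)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:star}]
Write $\beta=\beta(\G)$. It suffices to show that $|\G|\ge e^{-O(k)}N$, since
Lemma~\ref{lem:shadow} then applies and gives $\alpha\ge e^{-o(k)}$. This is
clear if $\beta\ge4^{-k}$.

Otherwise take $v=\lfloor1/(2^{k+1}\beta)\rfloor$ images of $\G$ under
independent uniform permutations of $[n]$. From each image, delete every member
that shares at least $\ell$ elements with a member of another image. A given
member is deleted with probability at most $v2^k\beta\le1/2$. So for some
outcome the remaining sets form an $\ell$-avoiding family of size at least
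$v|\G|/2\ge e^{-O(k)}N$. By Lemma~\ref{lem:shadow}, this family has a $t$-star
with at least $e^{-O(k)}N$ members. They all come from one image, so
$|\G|\ge e^{-O(k)}N$.
\end{proof}

\section{Proof of Theorem~\ref{thm:removal}}\label{sec:removal}

We may assume $\eps\le1$. If the theorem fails, there is a sequence satisfying
\eqref{eq:regime}, with $\ell$-avoiding families $\F$ from which at least
$e^{-o(k)}N$ members must be deleted. As in Friedgut and Regev~\cite{FRe}, take
a maximal matching in the graph on $\F$ whose edges are the pairs $(A,A')$ with
$|A\cap A'|<t$. Deleting its vertices leaves a $t$-intersecting family. So the
matching has at least $e^{-o(k)}N$ pairs, and each has $|A\cap A'|<\ell$.

Apply Proposition~\ref{prop:star} to the first members of the pairs, and keep
the pairs whose first member lies in the resulting star. Do the same with the
second members of these pairs. We obtain $t$-sets $T,T'$ and at least
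$e^{-o(k)}N$ pairs with $T\subseteq A$ and $T'\subseteq A'$.

Consider the family of sets $A\setminus T$ and the family of sets
$A'\setminus T'$. The orderings of their regular members form two subsets of
$[n]^d$, each of measure $e^{-o(k)}$. By the bounded differences
inequality~\cite{McD}, these subsets are at Hamming distance $o(k)$. So two
regular members share $d-o(k)\ge b$ elements, and Lemma~\ref{lem:close} gives
$|T\cap T'|=t-o(k)$.

For each pair, $I=(A\cap A')\setminus(T\cup T')$ has size
$i\le\ell-|T\cap T'|=o(k)$. By the pigeonhole principle we may fix $i$, the set
$I$, and the traces of $A$ and $A'$ on $T\triangle T'$. The number of remaining
pairs is at least
\[
 e^{-o(k)}N\Big/\binom ni\ge e^{-o(k)}\binom n{d-i},
\]
by \eqref{eq:binom} and the identity
$\binom nd\binom di=\binom ni\binom{n-i}{d-i}$.

Put $J=T\cup T'\cup I$. In every remaining pair, the sets $A\setminus J$ and
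$A'\setminus J$ are disjoint. Their sizes $a$ and $a'$ do not depend on the
pair, and lie between $d-o(k)$ and $d-i$. So these sets form two families of
density $e^{-o(k)}$. The number $j=\ell-|A\cap A'|$ is also the same for all
pairs, and $1\le j=o(k)$. By Proposition~\ref{prop:dense}, the two families
realize $j$. The corresponding members of $\F$ meet in $j$ elements outside $J$
and in $\ell-j$ elements inside $J$. This is a contradiction.
\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Optimal Frankl families are $\ell$-avoiding. So, if the theorem fails, there is
a sequence with $k\ge(2+\eps)t$ and $R\to\infty$, and there are
$\ell$-avoiding families $\F$ with $|\F|\ge\AK(n,k,t)$ that are not optimal
Frankl families. By the theorem of Frankl and F\"uredi~\cite{FF} quoted in the
introduction, $k$ cannot be bounded along a subsequence. Thus
\eqref{eq:regime} holds.

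By Theorem~\ref{thm:removal}, deleting at most $e^{-\gamma k}N$ members of $\F$
leaves a $t$-intersecting family. By Proposition~\ref{prop:stability}, this
family lies in an optimal Frankl family $\K$. Hence $\G=\F\setminus\K$
satisfies
\begin{equation}\label{eq:remainder}
 |\G|\le e^{-\gamma k}N .
\end{equation}
Since $|\F|\ge|\K|$ and $\F\ne\K$, the family $\G$ is nonempty, and
Lemma~\ref{lem:outside}(ii) gives
\[
 |\G|\ge|\K\setminus\F|\ge e^{-o(k)}\beta(\G)N .
\]
Proposition~\ref{prop:star} now yields $|\G|\ge e^{-o(k)}N$, which contradicts
\eqref{eq:remainder}.
\qed

\section{Concluding remarks}\label{sec:remarks}

The constant $2$ in Theorem~\ref{thm:main} cannot be lowered, because stars are
not extremal for $k<2t$ and large $n$~\cite{FF}. The constant $C_\eps$ must
also depend on $\eps$. Let $k=\lceil(2+\eps)t\rceil$ with $t$ large, and let
$4\le R\le1/(3\eps)$. By Theorem~\ref{thm:ak}, an optimal Frankl family has
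$r+1\ge(t-1)/(2R)$, and hence $k-t-r<t-1$. Its members have fewer than $t-1$
elements outside $Z$. So it remains $(t-1)$-avoiding when a $k$-set disjoint
from $Z$ is added. This shows that $C_\eps=\Omega(1/\eps)$.

Our proof uses an ultrafilter and gives no explicit value of $C_\eps$. It would
be interesting to know whether $C_\eps=O(1/\eps)$. We also obtain no new bound
on $n$ when $2t\le k\le(2+o(1))t$ with the error term tending to zero quickly.
The gap $\eta$ in \eqref{eq:slack} then vanishes. Moreover, families in which
all intersections have fewer than $t-1$ elements then come within a factor
$R^{o(k)}$ of a star when $R\to\infty$, so Proposition~\ref{prop:rough} fails.
We do not know whether the theorem of Frankl and F\"uredi holds with $n_0(k)$
polynomial in $k$ when $k=2t$.

\begin{thebibliography}{99}

\bibitem{AK} R.~Ahlswede and L.~H. Khachatrian, \emph{The complete intersection
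theorem for systems of finite sets}, European J. Combin. \textbf{18} (1997),
125--136.

\bibitem{BT} B.~Bollob\'as and A.~Thomason, \emph{Threshold functions},
Combinatorica \textbf{7} (1987), 35--38.

\bibitem{CGFS} F.~R.~K. Chung, R.~L. Graham, P.~Frankl and J.~B. Shearer,
\emph{Some intersection theorems for ordered sets and graphs}, J. Combin.
Theory Ser. A \textbf{43} (1986), 23--37.

\bibitem{ES} G.~Elek and B.~Szegedy, \emph{A measure-theoretic approach to the
theory of dense hypergraphs}, Adv. Math. \textbf{231} (2012), 1731--1772.

\bibitem{Ellis} D.~Ellis, \emph{Intersection problems in extremal
combinatorics: theorems, techniques and questions old and new},
arXiv:2107.06371.

\bibitem{EKL} D.~Ellis, N.~Keller and N.~Lifshitz, \emph{Stability for the
Complete Intersection Theorem, and the forbidden intersection problem of
Erd\H{o}s and S\'os}, arXiv:1604.06135.

\bibitem{Erdos} P.~Erd\H{o}s, \emph{Problems and results in graph theory and
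combinatorial analysis}, Proc. Fifth British Combinatorial Conference
(Aberdeen, 1975), 169--192.

\bibitem{EKR} P.~Erd\H{o}s, C.~Ko and R.~Rado, \emph{Intersection theorems for
systems of finite sets}, Quart. J. Math. Oxford (2) \textbf{12} (1961),
313--320.

\bibitem{Frankl77} P.~Frankl, \emph{On families of finite sets no two of which
intersect in a singleton}, Bull. Austral. Math. Soc. \textbf{17} (1977),
125--134.

\bibitem{Frankl78} P.~Frankl, \emph{The Erd\H{o}s--Ko--Rado theorem is true for
$n=ckt$}, Colloq. Math. Soc. J\'anos Bolyai \textbf{18} (1978), 365--375.

\bibitem{FF} P.~Frankl and Z.~F\"uredi, \emph{Forbidding just one
intersection}, J. Combin. Theory Ser. A \textbf{39} (1985), 160--176.

\bibitem{FK} P.~Frankl and G.~O.~H. Katona, \emph{If the intersection of any
$r$ sets has a size $\ne r-1$}, Studia Sci. Math. Hungar. \textbf{14} (1979),
47--49.

\bibitem{FLST} P.~Frankl, S.~J. Lee, M.~Siggers and N.~Tokushige, \emph{An
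Erd\H{o}s--Ko--Rado theorem for cross $t$-intersecting families}, J. Combin.
Theory Ser. A \textbf{128} (2014), 207--249.

\bibitem{FR} P.~Frankl and V.~R\"odl, \emph{Forbidden intersections}, Trans.
Amer. Math. Soc. \textbf{300} (1987), 259--286.

\bibitem{FW} P.~Frankl and R.~M. Wilson, \emph{Intersection theorems with
geometric consequences}, Combinatorica \textbf{1} (1981), 357--368.

\bibitem{FRe} E.~Friedgut and O.~Regev, \emph{Kneser graphs are like Swiss
cheese}, Discrete Anal. (2018), Paper No.~2.

\bibitem{JJSW} B.~Janzer, Z.~Jin, B.~Sudakov and K.~Wu, \emph{Sunflowers and
Ramsey problems for restricted intersections}, arXiv:2504.15264.

\bibitem{KL} N.~Keller and N.~Lifshitz, \emph{The junta method for hypergraphs
and the Erd\H{o}s--Chv\'atal simplex conjecture}, Adv. Math. \textbf{392}
(2021), 107991.

\bibitem{KS} A.~Kupavskii and Y.~Shubin, \emph{On supersaturation in the
Erd\H{o}s--S\'os problem}, arXiv:2602.10292.

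\bibitem{KZ} A.~Kupavskii and D.~Zakharov, \emph{Spread approximations for
forbidden intersections problems}, Adv. Math. \textbf{445} (2024), 109653.

\bibitem{McD} C.~McDiarmid, \emph{On the method of bounded differences},
Surveys in Combinatorics 1989, Cambridge Univ. Press, 148--188.

\bibitem{Pajor} A.~Pajor, \emph{Sous-espaces $\ell_1^n$ des espaces de Banach},
Travaux en Cours 16, Hermann, Paris, 1985.

\bibitem{PS} Y.~Person and T.~Schweser, \emph{Intersecting families of loose
spanning hypertrees}, arXiv:2610.20443.

\bibitem{Wilson} R.~M. Wilson, \emph{The exact bound in the
Erd\H{o}s--Ko--Rado theorem}, Combinatorica \textbf{4} (1984), 247--257.

\end{thebibliography}
\end{document}
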